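\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\ol{\overline}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Degenerate Densities in Every Dimension]{Optimal Transports between Degenerate Densities\\ in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the quadratic optimal transport between densities on bounded convex domains $X,Y\subset\R^n$ that behave like powers $\alpha\geq\beta\geq0$ of the distance to the boundary. Jhaveri and Savin found the boundary expansion of the potential when $n=2$ and the domains are $C^{1,1}$ and uniformly convex. We prove this expansion in every dimension and without uniform convexity, when $X$ is $C^{1,\tau}$ for some $\tau>0$ and $Y$ is $C^{1,\sigma}$ for some $\sigma>(\alpha-\beta)/(2+\alpha+\beta)$. The condition on $Y$ is necessary. On arbitrary convex domains, we show that the transport is H\"older continuous with every exponent below $1$, and we find the optimal range of exponents for its inverse when $1+\alpha\leq3(1+\beta)$.
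\end{abstract}
\maketitle

\section{Introduction}

Given two densities $f$ and $g$ of equal mass, concentrated on domains $X$ and $Y$ in $\R^n$, the quadratic optimal transport problem asks for the map that rearranges $f$ into $g$ with the least mean square displacement. Brenier proved that this map is the gradient $T=\nabla u$ of a convex function (\cite{B}), which solves, in a weak sense,
\[
g(\nabla u)\det D^2u=f\quad\text{and}\quad\nabla u(X)=Y.
\]

For convex domains and densities bounded away from zero and infinity, the boundary behavior of $T$ is well understood. Caffarelli showed that $T$ is globally H\"older continuous (\cite{C1,C2}). H\"older continuity of $DT$ was obtained on smooth, uniformly convex domains by Delano\"e, Caffarelli, and Urbas (\cite{D,C3,U}), and on $C^{1,1}$ convex domains by Chen, Liu, and Wang (\cite{CLW}). Using a monotonicity formula, Collins and Tong lowered the requirement to $C^{1,\tau}$. They also proved that $T$ is H\"older continuous with every exponent below $1$ on arbitrary convex domains (\cite{CT}), extending a planar theorem of Savin and Yu (\cite{SY}). Chen, Li, and Wang then allowed merely continuous densities (\cite{CLiW}), and Collins, Firester, and Tong studied when $T$ is Lipschitz at a corner (\cite{CFT}).

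Less is known when the densities vanish at the boundary. Throughout this paper, $n\geq2$, the sets $X$ and $Y$ are open, bounded, and convex, and
\[
f=a\,d_{\partial X}^{\alpha}\ \text{ in }X\quad\text{and}\quad g=b\,d_{\partial Y}^{\beta}\ \text{ in }Y.
\]
Here $\alpha,\beta\geq0$, and $a\in C^{0,\mu}(\ol X)$ and $b\in C^{0,\omega}(\ol Y)$ are positive, with $\mu,\omega\in(0,1]$. Jhaveri and Savin (\cite{JS}) proved that $T$ is H\"older continuous with some exponent. They also showed that the transport between half-spaces with densities $x_n^\alpha$ and $y_n^\beta$ is given, up to the symmetries of the problem, by the potential
\[
U(x):=\frac{|x'|^2}{2}+\gamma^{\frac{\beta}{1+\beta}}\frac{x_n^{1+\gamma}}{(1+\gamma)\gamma},\qquad\gamma:=\frac{1+\alpha}{1+\beta}.
\]
Their main theorem says that $U$ describes $u$ near every boundary point, provided that $n=2$ and both domains are $C^{1,1}$ and uniformly convex. In higher dimensions, \cite{CT} contains pointwise results for homogeneous densities on cones. We know of no global result beyond H\"older continuity with an unspecified exponent.

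Our first theorem removes the restriction on the dimension and the uniform convexity, and it identifies how smooth the target has to be. Exchanging $f$ and $g$ inverts $T$, so we may take $\alpha\geq\beta$. Set
\[
\sigma_0:=\frac{\gamma-1}{\gamma+1}=\frac{\alpha-\beta}{2+\alpha+\beta}.
\]
Let $v$ be the Legendre transform of $u$, let $U^*(y)=\frac12|y'|^2+c_{\alpha,\beta}\,y_n^{1+1/\gamma}$ be that of $U$, and let $\nu_X$ and $\nu_Y$ denote inner unit normals.

\begin{theorem}\label{thm:main}
Let $\alpha\geq\beta$. Suppose that $X$ is $C^{1,\tau}$ and $Y$ is $C^{1,\sigma}$, with $0<\tau\leq1$ and $\sigma_0<\sigma\leq1$. Let $\lambda\in(0,1)$ satisfy
\[
\lambda\leq\min\Big\{\sigma-\sigma_0,\ \frac{2\tau}{1+\gamma},\ \frac{2\mu}{1+\gamma},\ \omega\Big\}.
\]
Then there is a constant $C$ for which the following hold.
\begin{enumerate}
\item[(i)] $\nu_X(z)\cdot\nu_Y(T(z))\geq1/C$ for all $z\in\partial X$.
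\item[(ii)] Let $z\in\partial X$, and translate so that $z=T(z)=0$ and $u(0)=v(0)=0$. There is a linear map $M$ with $|M|+|M^{-1}|\leq C$, $M^{-1}X\subset\{x_n>0\}$, and $M^tY\subset\{y_n>0\}$ such that
\[
|u\circ M-U|\leq CU^{1+\frac\lambda2}\text{ in }M^{-1}X\quad\text{and}\quad|v\circ M^{-t}-U^*|\leq C(U^*)^{1+\frac\lambda2}\text{ in }M^tY.
\]
\item[(iii)] $C^{-1}d_{\partial X}^\gamma\leq d_{\partial Y}\circ T\leq Cd_{\partial X}^\gamma$ and $T^{-1}\in C^{0,1/\gamma}(\ol Y)$. Moreover, $T\in C^{1,\lambda}(\ol X)$ if $\gamma=1$, and $T\in C^{1,\min\{\lambda,\gamma-1\}}(\ol X)$ if $\gamma>1$.
\end{enumerate}
Conversely, if $X$ is $C^{1,\tau}$ and {\rm(ii)} holds for some $\lambda>0$, then $Y$ is $C^{1,\sigma}$ for some $\sigma>\sigma_0$.
\end{theorem}

\begin{remark}
For $n=2$ and $\sigma=\tau=1$, part (ii) contains the expansion of \cite[Theorem 1.2]{JS}, without the restrictions $\lambda\leq2\alpha/(1+\gamma)$ and $\lambda\leq\beta$ imposed there. For $\alpha=\beta=0$, we recover the $C^{2,\lambda}$ estimate of \cite{CT}. The bound $\gamma-1$ in (iii) is forced by the term $x_n^{1+\gamma}$ in $U$.
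\end{remark}

Our second theorem concerns domains with no regularity beyond convexity.

\begin{theorem}\label{thm:convex}
Let $\alpha\geq\beta$, and let $X$ and $Y$ be arbitrary open, bounded convex sets.
\begin{enumerate}
\item[(i)] $T\in C^{0,\kappa}(\ol X)$ for every $\kappa<1$.
\item[(ii)] If $\gamma\leq3$, or if $Y$ is $C^{1,\sigma}$ for some $\sigma>\sigma_0$, then $T^{-1}\in C^{0,\kappa}(\ol Y)$ for every $\kappa<1/\gamma$.
\end{enumerate}
\end{theorem}

The exponent $1/\gamma$ cannot be exceeded, by Theorem~\ref{thm:main}(iii), and $T$ need not be Lipschitz when $\alpha=\beta=0$ (\cite{CT,CFT}). It is natural to ask whether (ii) holds for every convex $Y$ when $\gamma>3$. We do not settle this question.

The main new ingredient is an inequality between the rates at which the sections of $u$ and $v$ approach the boundary (Proposition~\ref{prop:key}). Its linear part follows from the monotonicity formula of \cite{CT}, which is not sharp on $U$ when $\alpha\neq\beta$. Our inequality has additional quadratic terms and is an equality on $U$. It is motivated by the geometry of the metric $D^2u$, which goes back to Calabi (\cite{Ca}). Kolesnikov showed that this metric has nonnegative weighted Ricci curvature when the densities are log-concave (\cite{K}). Klartag and Kolesnikov used the third order term in that curvature to control the logarithms of the eigenvalues of $D^2u$ (\cite{KK}). We retain this term in a Bishop--Gromov comparison, which we prove through displacement convexity, in the spirit of \cite{M,LV}. Since our data are too rough for Riemannian geometry, we replace geodesics by finite chains whose vertices are midpoints of their neighbors alternately in $X$ and in $Y$.

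Section~\ref{sec:prelim} recalls the geometry of sections. Section~\ref{sec:pog} contains a Pogorelov estimate, and Section~\ref{sec:vol} contains the comparison inequality. In Section~\ref{sec:obl}, we combine them to prove strict obliqueness and Theorem~\ref{thm:convex}. In Section~\ref{sec:main}, we prove Theorem~\ref{thm:main}, using the Liouville theorem and the improvement of flatness lemma of \cite{JS}, both of which hold in every dimension.

\section{Preliminaries}\label{sec:prelim}

Constants $c$ and $C$ depend only on the data, and never on a base point or a height $h$. We write $A\sim B$ if $cB\leq A\leq CB$, and likewise for inclusions of sets. A term $o(1)$ tends to zero with $h$, uniformly in the base point. We identify densities with measures. We let $d$ and $d^*$ be the signed distances to $\partial X$ and $\partial Y$, positive inside; they are concave on $\R^n$. Until Section~\ref{sec:obl}, we do not assume that $\alpha\geq\beta$. Hence every statement has a \emph{dual}, in which $(X,f,u)$ and $(Y,g,v)$ are exchanged.

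The measures $f$ and $g$ are doubling, so $T:\ol X\to\ol Y$ is a bi-H\"older homeomorphism (\cite[Theorem 1.1, Corollary 2.5, and Lemma 2.6]{JS}). By Caffarelli's interior estimates (\cite{C0,C1}), $T:X\to Y$ is a $C^1$ diffeomorphism. We extend the potentials to $C^1$ functions on $\R^n$ by
\[
u(x)=\max_{y\in\ol Y}\,(x\cdot y-v(y))\quad\text{and}\quad v(y)=\max_{x\in\ol X}\,(x\cdot y-u(x)).
\]

Given a base point $z\in\ol X$, we translate so that $z=T(z)=0$ and $u(0)=v(0)=0$. Then $u,v\geq0$. Define
\[
S_h:=\{x\in\ol X:u\leq h\},\quad S_h^*:=\{y\in\ol Y:v\leq h\},\quad K_h:=\{x:|x\cdot y|\leq h\text{ for all }y\in S_h^*\},
\]
and let $K_h^*$ be the dual of $K_h$. When the base point has to be displayed, we write $S_h(z)$ for the section in its original position. Set
\[
m_h:=f(S_h),\quad p_h:=\max_{S_h}d,\quad q_h:=\max_{S_h^*}d^*.
\]
For $\Lambda\geq1$, convexity gives $S_h\subset S_{\Lambda h}\subset\Lambda S_h$, $K_h\subset K_{\Lambda h}\subset\Lambda K_h$, and $p_{\Lambda h}\leq\Lambda p_h$.

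\begin{lemma}\label{lem:sec}
For all $z\in\ol X$, $h>0$, and $\Lambda\geq1$:
\begin{enumerate}
\item[(a)] $T(S_h)\subset S^*_{Ch}$ and $S_h\subset CK_h$. Also, $K_h\subset B_{Ch^c}$ if $h\leq1$.
\item[(b)] $u\leq C_\Lambda h$ and $\nabla u\in S^*_{C_\Lambda h}$ on $\Lambda K_h$.
\item[(c)] If $S_h\subset X$, then $cK_h\subset S_h$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S_h^c=\{u<\ell\}$ be the centered section: $\ell$ is affine, $\ell(0)=h$, and $S_h^c$ has barycenter $0$. By \cite[Lemma 3.3 and Corollaries 3.5, 3.7, and 3.8]{JS},
\begin{gather*}
S^c_{ch}\subset\tfrac12S_h^c,\qquad S^c_{ch}\cap\ol X\subset S_h\subset S^c_{Ch},\qquad S^*_{ch}\subset T(S_h)\subset S^*_{Ch},\\
\nabla u(S_h^c)\subset S^*_{Ch},\qquad\nabla u(S_h^c)-\nabla\ell\sim h(S_h^c)^\circ,
\end{gather*}
where $^\circ$ denotes the polar body. Hence $S_h^*-S_h^*\sim h(S_h^c)^\circ$, that is, $K_h\sim S_h^c$. This gives (a) and (c). It also gives $\Lambda K_h\subset S^c_{C_\Lambda h}$, and (b) follows because $u\leq x\cdot\nabla u$.
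\end{proof}

We use two elementary facts about a convex body $S$. First, if $\varphi\geq0$ is concave on $S$, then
\begin{equation}\label{eq:conc}
|\{\varphi<\epsilon\max\varphi\}|\leq n\epsilon|S|,
\end{equation}
as one sees by contracting $S$ toward a maximum point. Second, if $0,w\in S$ and $\psi$ is convex with $|\nabla\psi\cdot w|\leq B$ in $S$, then the pointwise Hessian of $\psi$ satisfies
\begin{equation}\label{eq:hess}
\int_SD^2\psi\,w\cdot w\leq2nB|S|.
\end{equation}
To see this, integrate along lines parallel to $w$, and use that the projection of $S$ onto $w^\perp$ has area at most $n|S|/|w|$.

By \eqref{eq:conc} and Lemma~\ref{lem:sec}(a),
\begin{equation}\label{eq:mass}
m_h\sim|S_h|\,p_h^\alpha\sim|S_h^*|\,q_h^\beta\quad\text{and}\quad m_h^2\leq Ch^np_h^\alpha q_h^\beta.
\end{equation}
In particular, $m_{\Lambda h}\leq C\Lambda^{n+\alpha}m_h$.

Suppose that $z\in\partial X$. Choose $e_*$ with $B_c(e_*)\subset Y$, and, for small $h$, define $s_h$ by $v(s_he_*)=h$. The point $\nabla v(s_he_*)$ lies in $S_{Ch}$, and $\nabla v(s_he_*)\cdot e_*\geq h/s_h$. Thus
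\begin{equation}\label{eq:ray}
ch\leq s_h\leq Cq_h,\qquad\max_{x\in S_h}x\cdot e_*\geq\frac{ch}{s_h},\qquad\diam S_h\geq\frac{ch}{q_h}.
\end{equation}

Finally, for $x,x'\in\ol X$ and $y\in\ol Y$, let
\[
D(x,y):=u(x)+v(y)-x\cdot y\quad\text{and}\quad\delta(x,x'):=(x-x')\cdot(Tx-Tx')=D(x,Tx')+D(x',Tx).
\]
Applying Lemma~\ref{lem:sec}(a) at the base point $x'$, we find that
\begin{equation}\label{eq:quasi}
D(x,Tx')\sim\delta(x,x')\quad\text{and}\quad\delta(x,x'')\leq C\big(\delta(x,x')+\delta(x',x'')\big).
\end{equation}

\section{A Pogorelov Estimate}\label{sec:pog}

The sections of $v$ shrink at least like $h^{1/2}$ in any direction along which $f$ is almost invariant. The idea of deducing this from Pogorelov's estimate is due to Caffarelli (\cite{C3}; see also \cite{CLW}). We have no uniform density estimate, so, as in \cite{CLiW}, we allow the source to collapse in the limit.

\begin{lemma}\label{lem:pog}
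There is a constant $C_0$ with the following property. For every $\theta\in(0,1)$, there are $\Lambda$ and $h_0$ such that if $z\in\partial X$, $h\leq h_0$, $e\in K_h$, and $\dist(\pm\Lambda e,X)\leq p_h/\Lambda$, then
\[
|y\cdot e|\leq C_0\theta^{\frac12}h\quad\text{for all }y\in S^*_{\theta h}.
\]
\end{lemma}

\begin{proof}
Consider a sequence of base points, heights $h=h_j\to0$, and vectors $e_j$ satisfying the hypotheses with $\Lambda=j$. It suffices to prove the conclusion along a subsequence, with a constant independent of $\theta$ and of the sequence.

\medskip
{\bf Step 1: A limit problem.}
Divide $u$ by $h$, divide both measures by $m_h$, and change variables linearly so that $B_1\subset K_1\subset B_{\sqrt n}$. Denote the rescaled objects by $u_j,v_j,f_j,g_j$. Then $S_1^*\subset B_1$, and $S_1^*$ contains a ball $B_c(y_0)$. So $u_j\geq y_0\cdot x+c|x|-1$, and $\{u_j\leq y_0\cdot x+3\}\subset B_{R-2}$ for a fixed $R$. By Lemma~\ref{lem:sec}(b), $\nabla u_j(B_R)\subset G_j:=S^*_{C}$ for a fixed $C$. The map $\nabla v_j$ takes $g_j|_{G_j}$ to a measure that is supported in a fixed ball and agrees with $f_j$ in $B_R$.

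Along a subsequence, $e_j\to e$, the sets $G_j$ converge to a convex body $G$, and $g_j|_{G_j}$ converges to $g_\infty$, a multiple of $q^\beta|_G$ with $q$ concave and positive inside $G$. Also, $v_j\to v_\infty$ inside $G$, and $f_j\rightharpoonup f_\infty:=(\nabla v_\infty)_\#g_\infty$ in $B_R$. The measure $f_\infty$ may be singular. Finally, $u_j\to u_\infty:=\sup_G(x\cdot y-v_\infty)$ uniformly in $B_R$.

We claim that $\partial_ef_\infty=0$ in $B_R$. For $|s|\leq1$, let $\Psi(x)=(1-1/j)x+se_j$. In the original variables, $d(sje_j)\geq-p_h/j$, so concavity gives
\[
d(\Psi(x))\geq(1-1/j)\,d(x)-p_h/j^2\geq(1-2/j)\,d(x)\quad\text{whenever }d(x)\geq p_h/j.
\]
By \eqref{eq:conc}, the remaining points of $S_{Ch}$ have mass $o(m_h)$. The oscillation of $a$ on $S_{Ch}$ tends to zero. Hence $\int\varphi\,df_\infty\geq\int\varphi(\cdot+se)\,df_\infty$ for continuous $\varphi\geq0$, as long as both integrands are supported in $B_R$. Using both signs of $s$ proves the claim.

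\medskip
{\bf Step 2: Regularization.}
Mollify $f_\infty$ at scale $\epsilon$, add $\epsilon$, and restrict the result to a large ball containing $B_R$ and the support of the mollification. Mollify $\log g_\infty$ at scale $\epsilon/2$, and restrict its exponential to $\{y\in G:\dist(y,\partial G)>\epsilon\}$. After equalizing masses, we have smooth densities $f_\epsilon$ and $g_\epsilon$, bounded away from zero and infinity on convex domains. Moreover, $\partial_ef_\epsilon=0$ in $B_{R-1}$, the density $g_\epsilon$ is log-concave, and $g_\epsilon\leq Cg_\epsilon(y_0)$.

The potential $u_\epsilon$ of the transport from $f_\epsilon$ to $g_\epsilon$ is smooth (\cite{C1}). The dual potentials are uniformly Lipschitz, and their limits push $g_\infty$ to $f_\infty$. So, by Brenier's uniqueness theorem, they converge to $v_\infty$ up to constants. Therefore, $u_\epsilon\to u_\infty$ uniformly in $B_R$, up to constants.

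\medskip
{\bf Step 3: The maximum principle.}
We may assume that $e\neq0$. Let $w:=u_\epsilon-y_0\cdot x-2$. Then $\{w<0\}\cap B_R\Subset B_{R-1}$, and $w\leq-1$ in $B_c$. Also,
\[
\log\det D^2w=\log f_\epsilon+W(\nabla w),\quad\text{where }W:=-\log g_\epsilon(\cdot+y_0)\text{ is convex.}
\]
Use the subscript $1$ for differentiation along $e$, and let $\mathcal L:=w^{ij}\partial_{ij}-W_k(\nabla w)\partial_k$. Then
\[
\mathcal Lw_1=0,\qquad\mathcal Lw_{11}\geq w^{ik}w^{jl}w_{1ij}w_{1kl},\qquad\mathcal Lw\leq n+W(0)-W(\nabla w)\leq C.
\]
Consider a maximum point of $\log|w|+\log w_{11}+\frac12w_1^2$ in $\{w<0\}\cap B_R$. After a linear change of variables in which $e$ is the first basis vector, $D^2w$ is diagonal there. Hence $w_i/w=-w_{11i}/w_{11}$ for $i\geq2$, and
\[
0\geq\frac Cw-\sum_i\frac{w_i^2}{w_{ii}w^2}+\sum_{i,j}\frac{w_{1ij}^2}{w_{11}w_{ii}w_{jj}}-\sum_i\frac{w_{11i}^2}{w_{11}^2w_{ii}}+w_{11}\geq\frac Cw-\frac{w_1^2}{w_{11}w^2}+w_{11}.
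\]
Since $|w_1|\leq C$, we find that $|w|w_{11}\leq C$. So $\partial_{ee}u_\infty\leq C$ in $B_c$.

As $u_\infty\geq0=u_\infty(0)$, it follows that $u_j(\pm c\theta^{1/2}e_j)\leq C\theta$ for large $j$. Thus, for $y\in S_\theta^*$,
\[
\pm c\theta^{\frac12}e_j\cdot y\leq u_j(\pm c\theta^{\frac12}e_j)+v_j(y)\leq C\theta.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:pog}
Suppose that $p_h\geq h^{\kappa+o(1)}$ for all base points in a set $\Sigma\subset\partial X$. Then, for these base points and all unit vectors $e$,
\[
\max_{y\in S_h^*}|y\cdot e|\leq h^{1-\max\{\frac12,\kappa\}-o(1)}.
\]
If $X$ is $C^{1,\sigma}$ and $e$ is tangent to $\partial X$ at the base point, then $\kappa$ can be replaced by $\kappa/(1+\sigma)$.
\end{proposition}

\begin{proof}
Put $\sigma=0$ in the first case. In both cases, $\dist(te,X)\leq C|t|^{1+\sigma}$. Let
\[
l_h:=h/\max_{S_h^*}|y\cdot e|\geq ch,
\]
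so that $l_he\in K_h$. Fix $\kappa'>\max\{1/2,\kappa/(1+\sigma)\}$, and choose $\theta$ with $C_0\theta^{\kappa'}\leq\theta^{1/2}$. If $h$ is small and $l_h\leq h^{\kappa'}$, then Lemma~\ref{lem:pog} applies to $l_he$ and gives $l_{\theta h}\geq\theta^{\kappa'}l_h$. Otherwise, $l_{\theta h}\geq\theta l_h\geq\theta h^{\kappa'}$. By iteration, $l_h\geq c(\kappa')h^{\kappa'}$.
\end{proof}

\section{A Volume Comparison along Chains}\label{sec:vol}

We call $(\eta,\xi)$ a \emph{limit pair} for $\Sigma\subset\partial X$ if
\[
p_h=h^{\frac12-\eta+o(1)}\quad\text{and}\quad q_h=h^{\frac12+\xi+o(1)}
\]
along some sequence of base points in $\Sigma$ and heights $h\to0$. Since $ch\leq p_h,q_h\leq C$, the limit pairs form a compact subset of $[-\frac12,\frac12]^2$. For the potential $U$, we have $\eta=\xi=\sigma_0/2$.

\begin{proposition}\label{prop:key}
Every limit pair satisfies
\begin{equation}\label{eq:key}
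\alpha\eta_+^2+(2+\beta)\xi_+^2\leq\tfrac12(\alpha\eta-\beta\xi)
\end{equation}
and, dually,
\begin{equation}\label{eq:keydual}
(2+\alpha)\eta_-^2+\beta\xi_-^2\leq\tfrac12(\alpha\eta-\beta\xi).
\end{equation}
\end{proposition}

\subsection{Chains}
Let $N$ be a large odd integer. A \emph{chain} is a sequence $x_0,\dots,x_N\in\ol X$. We write $y_k:=T(x_k)$. The cost of its $k$th step, for $0\leq k<N$, is
\[
c_k:=D(x_k,y_{k+1})\text{ if $k$ is even}\quad\text{and}\quad c_k:=D(x_{k+1},y_k)\text{ if $k$ is odd.}
\]
Its \emph{energy} is $\sum c_k$.

\begin{lemma}\label{lem:chain}
Suppose that a chain has the least energy among chains with the same endpoints. Then, for $0<k<N$,
\begin{equation}\label{eq:mid}
x_k=\tfrac12(x_{k-1}+x_{k+1})\text{ if $k$ is odd}\quad\text{and}\quad y_k=\tfrac12(y_{k-1}+y_{k+1})\text{ if $k$ is even.}
\end{equation}
Moreover, $c_k\leq C\delta(x_0,x_N)/N^2$ for all $k$, with $C$ independent of $N$.
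\end{lemma}

\begin{proof}
If $k$ is odd, $y_k$ minimizes $2v(y)-(x_{k-1}+x_{k+1})\cdot y$ over $\ol Y$, which gives \eqref{eq:mid}. The even case is dual.

If a segment $[x,x']$ is cut into $l$ equal pieces, the values of $\delta$ on the pieces add up to $\delta(x,x')/l$. So the energy is at most $\delta(x_0,x_N)/N$.

By \eqref{eq:quasi}, we can fix an even $l$ such that $\delta(x_k,x_{k+1})\leq\frac12(l+1)c_k$ for every step of every chain. Some block of $l+1$ consecutive steps has total cost at most $C\delta(x_0,x_N)/N^2$. Suppose that the $k$th step is not in this block. Replace the block by a single step, and cut $[x_k,x_{k+1}]$ into $l+1$ equal pieces. Since $l$ is even, the other steps keep their costs. By minimality and \eqref{eq:quasi}, $c_k\leq\frac12c_k+C\delta(x_0,x_N)/N^2$.
\end{proof}

\subsection{Two scales}
Set $L:=\log N$ and $\theta:=N^{-2}$. For $F=m,p,q,s$, write $\Delta F:=\log(F_h/F_{\theta h})$.

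\begin{lemma}\label{lem:window}
Let $t_0,t_1\in[0,1]$ and $t_2\in[1,2]$. If $z\in\partial X$ and $h\leq h_0(N)$, then
\[
\Delta m+\alpha(t_1-1)\Delta p+\beta(t_2-1)\Delta q+2t_0\Delta s\leq\Big(n+2t_0+t_0^2+\frac\alpha2t_1^2+\frac\beta2t_2^2\Big)L+C\log L,
\]
with $C$ independent of $N$.
\end{lemma}

\begin{proof}
{\bf Step 1: A random chain.}
Define two probability densities with respect to $f$:
\[
\rho_0:=m_{\theta h}^{-1}\mathbf 1_{S_{\theta h}}\quad\text{and}\quad\rho_N:=Z^{-1}e^{-u/h}\mathbf 1_{S_{2Lh}}.
\]
Here $Z\sim m_h$. Among all probability measures on chains for which $x_0$ has law $\rho_0f$ and $x_N$ has law $\rho_Nf$, choose one with the least expected energy. As the energy is continuous, the usual perturbation argument shows the following.
\begin{itemize}
\item[$(*)$] The total energy of finitely many chains in the support does not decrease if they are replaced by chains with the same collections of initial and of final points.
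\end{itemize}
In particular, Lemma~\ref{lem:chain} applies to each chain in the support. By \eqref{eq:quasi},
\begin{equation}\label{eq:speed}
c_k\leq C\theta\,(h+u(x_N)),\qquad x_1\in S_{CL\theta h},\qquad x_{N-1}\in S_{CLh},
\end{equation}
and the whole chain lies in $S_{C(N)h}$. Taking $h_0(N)$ small, we may assume that $\log a(x_k)$ and $\log b(y_k)$ vary by at most $N^{-2}$ along the chain.

We claim that every $x_k$ has an absolutely continuous law. Suppose that this holds for $x_{k-1}$, with $0<k<N$ and $k$ odd. Then $x_{k-1}\in X$ almost surely, and hence $x_k\in X$ by \eqref{eq:mid}. Take two chains $(x_i)$ and $(x_i')$ in the support, exchange their tails after the index $k$, and choose the new $k$th points as midpoints. Property $(*)$ gives
\[
u(\bar x+w)+u(\bar x-w)\leq u(\bar x+\bar w)+u(\bar x-\bar w),
\]
where $\bar x=\frac12(x_k+x_k')$, $\bar w=\frac12(x_k-x_k')$, and $w=\frac12(x_{k-1}-x'_{k-1})-\bar w$. On compact subsets of $X$, the Hessian of $u$ is bounded above and below. So $|w|\leq C'|\bar w|$ when $x_k$ and $x_k'$ lie in such a subset, with $C'$ depending on the subset. Thus $x_{k-1}$ is a locally Lipschitz function of $x_k$, and $x_k$ cannot lie in a null set with positive probability. For even $k$, we argue with $v$ and $y_k$. This proves the claim.

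Let $\rho_kf$ be the law of $x_k$, and set
\[
J_k:=-\log\rho_k(x_k)\quad\text{and}\quad j_k:=J_{k+1}-J_k.
\]

\medskip
{\bf Step 2: An inequality along almost every chain.}
Each step involves one $x$-variable and one $y$-variable. By $(*)$, their joint law has cyclically monotone support. So the $x$-variable of the $k$th step is $\nabla\psi_k$ of its $y$-variable, for some convex $\psi_k$. By McCann's change of variables theorem (\cite[Section 4]{M}), almost surely, $\psi_k$ has a positive definite pointwise Hessian $G_k$ at the $y$-variable, its Legendre transform has Hessian $G_k^{-1}$ at the $x$-variable, and the Jacobian equation holds. With $f_k:=f(x_k)$, $g_k:=g(y_k)$, and $\ell_k:=\log\det G_k$, this equation reads
\begin{equation}\label{eq:jac}
j_k=\log\frac{g_{k+1}}{f_k}-\ell_k\ \ (k\text{ even})\quad\text{and}\quad j_k=\log\frac{f_{k+1}}{g_k}+\ell_k\ \ (k\text{ odd}).
\end{equation}
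Differentiating \eqref{eq:mid} at density points, we obtain
\[
D^2v(y_k)=\tfrac12(G_{k-1}+G_k)\ \ (k\text{ odd})\quad\text{and}\quad D^2u(x_k)=\tfrac12(G_{k-1}^{-1}+G_k^{-1})\ \ (k\text{ even}).
\]

Let $e^{2\vartheta_{k,1}}\geq\dots\geq e^{2\vartheta_{k,n}}$ be the eigenvalues of $G_{k-1}G_k^{-1}$. From \eqref{eq:jac} and the Monge--Amp\`ere equation,
\[
j_{k-1}-j_k=2\sum_i\log\cosh\vartheta_{k,i}+
\begin{cases}
\log\big(f_k^2/f_{k-1}f_{k+1}\big)&k\text{ odd},\\
\log\big(g_k^2/g_{k-1}g_{k+1}\big)&k\text{ even}.
\end{cases}
\]
Write $d_k:=d(x_k)$ and $d_k^*:=d^*(y_k)$. By \eqref{eq:mid} and concavity, the last term is at least
\[
2\alpha\log\cosh\Big(\frac12\log\frac{d_{k+1}}{d_{k-1}}\Big)-\frac2{N^2}\quad\text{or}\quad2\beta\log\cosh\Big(\frac12\log\frac{d^*_{k+1}}{d^*_{k-1}}\Big)-\frac2{N^2},
\]
respectively.

We multiply by $k+2$ and sum over $0<k<N$. On the left, we get
\[
J_N-J_0+2j_0-(N+2)j_{N-1}.
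\]
On the right, we use
\[
2(k+2)\log\cosh\vartheta\geq2t\vartheta-\frac{t^2}{k+2}-\frac{C}{k^3}\quad\text{for }|t|\leq2,
\]
which holds because the Legendre transform of $\log\cosh$ is at most $\frac12r^2+r^4$ for $|r|\leq1$. We take $t=(-1)^k+t_0$ for $\vartheta_{k,1}$ and $t=(-1)^k$ for the other $\vartheta_{k,i}$. We take $t=t_1$ and $t=t_2$ for the terms containing $d$ and $d^*$. Each of the last two kinds occurs for half of the indices, so the terms $t^2/(k+2)$ add up to
\[
\Big(n+t_0^2+\frac\alpha2t_1^2+\frac\beta2t_2^2\Big)L+O(1).
\]

The linear terms containing $d$ and $d^*$ telescope. For the others, note that
\[
2\vartheta_{k,1}\geq\log\frac{G_{k-1}e_*\cdot e_*}{G_ke_*\cdot e_*}\quad\text{and}\quad2\sum_i\vartheta_{k,i}=\ell_{k-1}-\ell_k.
\]
Also, by \eqref{eq:jac},
\[
\sum_{k=1}^{N-1}(-1)^k(\ell_{k-1}-\ell_k)=2(J_N-J_0)-j_0-j_{N-1}-\log\frac{f_{N-1}}{f_0}-\log\frac{g_N}{g_1}.
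\]
Collecting terms, we arrive at
\begin{multline}\label{eq:path}
J_N-J_0+\alpha(t_1-1)\log\frac{d_{N-1}}{d_0}+\beta(t_2-1)\log\frac{d_N^*}{d_1^*}+t_0\log\frac{G_0e_*\cdot e_*}{G_{N-1}e_*\cdot e_*}\\
\leq3j_0-(N+1)j_{N-1}+\Big(n+t_0^2+\frac\alpha2t_1^2+\frac\beta2t_2^2\Big)L+C.
\end{multline}

\medskip
{\bf Step 3: The left side of \eqref{eq:path}.}
We now take expectations. Clearly, $J_N-J_0\geq\Delta m-C$. With respect to the normalized Lebesgue measure of $S_{\theta h}$, the law of $x_0$ has density at most $C$. With respect to that of $S^*_{CLh}$, the law of $y_N$ has density at most $L^C$. So \eqref{eq:conc} and \eqref{eq:speed} give
\[
\E\log\frac{d_{N-1}}{d_0}\leq\Delta p+C\log L\quad\text{and}\quad\E\log\frac{d_N^*}{d_1^*}\geq\Delta q-C\log L.
\]
These are the bounds we need, since $t_1\leq1\leq t_2$.

By \eqref{eq:speed}, we can choose $\psi_{N-1}$ with gradient in $S_{CLh}$ everywhere. Then \eqref{eq:hess}, with $w=s_he_*$, and Lemma~\ref{lem:sec}(a) give
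\[
\E[G_{N-1}e_*\cdot e_*]\leq L^Ch/s_h^2.
\]
By \eqref{eq:ray}, there is a $w\in S_{\theta h}$ with $w\cdot e_*\geq c\theta h/s_{\theta h}$. In the same way, $\E[G_0^{-1}w\cdot w]\leq L^C\theta h$. Since $(w\cdot e_*)^2\leq(G_0e_*\cdot e_*)(G_0^{-1}w\cdot w)$, Jensen's inequality yields
\[
\E\log\frac{G_0e_*\cdot e_*}{G_{N-1}e_*\cdot e_*}\geq2\Delta s-2L-C\log L.
\]

\medskip
{\bf Step 4: The right side of \eqref{eq:path}.}
By Jensen's inequality and \eqref{eq:speed}, $\E J_1\leq\log m_{CL\theta h}$. Hence $\E j_0\leq C\log L$. It remains to show that $\E[-j_{N-1}]\leq C/N$.

The integral of $e^{-u/h}f$ over $X\setminus S_{2Lh}$ is at most $Ce^{-L}m_h$. So, by Jensen's inequality,
\[
\E J_{N-1}\leq\frac{\E u(x_{N-1})}h+\log\int_Xe^{-u/h}f\leq\E J_N+\frac{\E[u(x_{N-1})-u(x_N)]}h+\frac CN.
\]
Let $r:=1/N$, and let $\mathcal R(y):=v((1+r)y)-v(y)-r\,y\cdot\nabla v(y)\geq0$. We have
\[
c_{N-1}=u(x_{N-1})-u(x_N)-y_N\cdot(x_{N-1}-x_N)
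\]
and $u(x_{N-1})+v((1+r)y_N)\geq(1+r)x_{N-1}\cdot y_N$. Together, these give
\[
u(x_{N-1})-u(x_N)\leq(N+1)c_{N-1}+N\mathcal R(y_N).
\]
By \eqref{eq:speed}, $\E c_{N-1}\leq Ch/N^2$.

To estimate $\mathcal R$, let $V(s)$ be the restriction of $v$ to a ray from the origin that meets $S_t^*$ in $[0,s_0]$. On this ray, $\mathcal R\leq rs\,(V'((1+r)s)-V'(s))$. Hence
\[
\int_0^{s_0}\mathcal R\,s^{n-1}\,ds\leq rs_0^n\big(V((1+r)s_0)-V(s_0)\big)\leq r^2s_0^nV(2s_0)\leq Cr^2s_0^n\,t,
\]
where the last inequality is from the dual of Lemma~\ref{lem:sec}(a) and (b). So $\int_{S_t^*}\mathcal R\,g\leq Cr^2t\,m_t$. We sum over $t=2^ih$, using the exponential decay of $\rho_N$, and find that $\E\mathcal R(y_N)\leq Ch/N^2$. Thus $\E[-j_{N-1}]\leq C/N$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Add up Lemma~\ref{lem:window} over the consecutive windows between $h$ and $h_0(N)$, of which there are $|\log h|/2L+O(1)$. Use the bounds $m_h^2\leq Ch^np_h^\alpha q_h^\beta$ and $s_h\leq Cq_h$, and divide by $|\log h|$. Letting $h\to0$ and then $N\to\infty$, we obtain
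\[
\alpha\big(t_1-\tfrac12\big)\big(\tfrac12-\eta\big)+\beta\big(t_2-\tfrac12\big)\big(\tfrac12+\xi\big)+2t_0\xi\leq\frac{t_0^2}2+\frac{\alpha t_1^2+\beta t_2^2}4.
\]
The choice $t_0=2\xi_+$, $t_1=1-2\eta_+$, and $t_2=1+2\xi_+$ gives \eqref{eq:key}. Duality replaces $(\alpha,\beta,\eta,\xi)$ by $(\beta,\alpha,-\xi,-\eta)$, which gives \eqref{eq:keydual}.
\end{proof}

\section{Strict Obliqueness and Proof of Theorem~\ref{thm:convex}}\label{sec:obl}

From now on, $\alpha\geq\beta$. Let $\xi_0:=\sigma_0/2$, so that $(2+\alpha+\beta)\xi_0=\frac12(\alpha-\beta)$.

\subsection{Limit pairs}

\begin{lemma}\label{lem:A}
At all boundary points,
\begin{equation}\label{eq:A}
p_h\geq h^{\frac12+o(1)},\qquad S_h^*\subset B_{h^{1/2-o(1)}},\qquad K_h\supset B_{h^{1/2+o(1)}}.
\end{equation}
Every limit pair has $\eta,\xi\geq0$. If $\xi>\xi_0$, then
\begin{equation}\label{eq:bad}
\tfrac12-\xi_0<\eta<\xi_0.
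\end{equation}
\end{lemma}

\begin{proof}
Take a limit pair for $\partial X$ with the least $\eta$, and suppose that $\eta<0$. By Proposition~\ref{prop:pog}, $q_h\leq\diam S_h^*\leq h^{1/2+\eta-o(1)}$, so $\xi\geq\eta$. The right side of \eqref{eq:keydual} is then at most $\frac12(\alpha-\beta)\eta\leq0$, while the left side is positive. Thus $\eta\geq0$ for all limit pairs. Proposition~\ref{prop:pog} now gives \eqref{eq:A}, and hence $\xi\geq0$.

Consider a point of $S_h$ at which $d=p_h$. By \eqref{eq:A}, a ball of radius $h^{1/2+o(1)}$ around it lies in $\ol X\cap CK_h\subset S_{Ch}$. So, by \eqref{eq:ray},
\[
|S_h|\geq h^{\frac{n-1}2+o(1)}\,h/q_h.
\]
On the other hand, $S_h^*$ has inradius at most $q_h$, so $|S_h^*|\leq h^{\frac{n-1}2-o(1)}q_h$. By \eqref{eq:mass},
\[
\alpha\eta+(2+\beta)\xi\leq\tfrac12(\alpha-\beta)=\alpha\xi_0+(2+\beta)\xi_0.
\]
If $\xi>\xi_0$, this forces $\alpha>0$ and $\eta<\xi_0$. Then, by \eqref{eq:key},
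\[
\alpha\eta\big(\tfrac12-\eta\big)\geq(2+\beta)\xi^2+\tfrac12\beta\xi>(2+\beta)\xi_0^2+\tfrac12\beta\xi_0=\alpha\xi_0\big(\tfrac12-\xi_0\big).
\]
That is, $(\eta-\xi_0)(\frac12-\xi_0-\eta)>0$, which proves \eqref{eq:bad}.
\end{proof}

Suppose that $Y$ is $C^{1,\sigma}$ with $\sigma>\sigma_0$, and let $\bar\xi$ be the largest $\xi$ among the limit pairs for a set $\Sigma$. By the dual of Proposition~\ref{prop:pog}, at base points in $\Sigma$,
\begin{equation}\label{eq:tang}
\max_{x\in S_h}|x\cdot e|\leq h^{\frac12-\varrho-o(1)}\text{ for all unit }e\perp\nu_Y,\quad\text{where }\varrho:=\frac{(\bar\xi-\sigma/2)_+}{1+\sigma}.
\end{equation}
Since $\bar\xi\leq\frac12$, we have
\begin{equation}\label{eq:rho}
\varrho<\tfrac12-\xi_0,\quad\text{and}\quad\varrho=0\text{ if }\bar\xi\leq\xi_0.
\end{equation}

\subsection{Strict obliqueness}

\begin{proposition}\label{prop:obl}
Let $Y$ be $C^{1,\sigma}$ with $\sigma>\sigma_0$. If $\alpha=\beta$, assume also that $X$ is $C^{1,\tau}$ for some $\tau>0$. Then $\nu\cdot\nu_Y(T(z))\geq c$ for all $z\in\partial X$ and all inner unit normals $\nu$ of supporting planes of $X$ at $z$.
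\end{proposition}

\begin{proof}
The set of pairs $(z,\nu)$ is compact, so it suffices to prove positivity at one point $z=0$. The extension of $v$ vanishes at $-t\nu$ for $t>0$, whereas $v>0$ in $Y$. So $-t\nu\notin Y$, and $\nu\cdot\nu_Y\geq0$.

Suppose that $\nu\cdot\nu_Y=0$, and let $\Sigma=\{0\}$. As $d\leq x\cdot\nu$, the estimate \eqref{eq:tang} shows that every limit pair has $\eta\leq\varrho$. By \eqref{eq:bad} and \eqref{eq:rho}, it follows that $\bar\xi\leq\xi_0$ and $\varrho=0$. Hence $\eta=0$, and then $\xi=0$ by \eqref{eq:key}. The dual of Proposition~\ref{prop:pog} gives
\begin{equation}\label{eq:round}
S_h\subset B_{h^{1/2-o(1)}}.
\end{equation}
So the dual of \eqref{eq:A} holds as well. As in the proof of Lemma~\ref{lem:A}, both $S_h$ and $S_h^*$ contain balls of radius $h^{1/2+o(1)}$. Thus both have volume $h^{n/2+o(1)}$, and \eqref{eq:mass} forces $\alpha=\beta$.

In this case, $X$ is $C^{1,\tau}$ and $\nu_Y$ is tangent to $\partial X$. Let $t:=h^{(1+\tau/2)/(2+2\tau)}$. The point $x:=-t\nu_Y+Ct^{1+\tau}\nu$ lies in $X$. By \eqref{eq:A}, $Ct^{1+\tau}\nu\in K_h$. Since $\nabla u\cdot\nu_Y\geq0$,
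\[
u(x)\leq u(Ct^{1+\tau}\nu)\leq Ch.
\]
But $|x|\geq t$, which contradicts \eqref{eq:round}.
\end{proof}

\begin{proposition}\label{prop:B}
If $\gamma\leq3$, or if $Y$ is $C^{1,\sigma}$ with $\sigma>\sigma_0$, then $q_h\geq h^{\frac\gamma{1+\gamma}+o(1)}$ at all boundary points.
\end{proposition}

\begin{proof}
Let $\Sigma=\partial X$. Since $\frac12+\xi_0=\frac{\gamma}{1+\gamma}$, we have to show that $\bar\xi\leq\xi_0$. Otherwise, take a limit pair with $\xi=\bar\xi$. By \eqref{eq:bad}, $\xi_0>\frac14$, that is, $\gamma>3$. So $Y$ is $C^{1,\sigma}$ and $\alpha>\beta$, and Proposition~\ref{prop:obl} applies. Also, $\varrho<\eta<\xi_0<\xi$.

Along the sequence defining the pair, \eqref{eq:ray} provides points $x\in S_h$ with $|x|\geq h^{1/2-\xi+o(1)}$. By \eqref{eq:tang}, their components orthogonal to $\nu_Y$ are $o(|x|)$. By obliqueness and since $x\in\ol X$, we get $x=|x|(\nu_Y+o(1))$.

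Let $\nu'$ be a supporting normal at the boundary point nearest to $x$, chosen so that $d(x)$ is the distance from $x$ to the corresponding plane. Then $d(x)\geq\nu'\cdot x$. By Proposition~\ref{prop:obl} and the continuity of $\nu_Y\circ T$, we have $\nu'\cdot x\geq c|x|$. Hence $\eta\geq\xi$, a contradiction.
\end{proof}

\subsection{Conclusion}
For $x\in X$, let $h(x)$ be the least height at which $S_h(x)$ meets $\partial X$, and let $z(x)$ be a point of contact.

\begin{lemma}\label{lem:global}
Let $0<\kappa\leq\frac12$. If $\diam S_h\leq Ch^\kappa$ at all boundary points, then $T^{-1}\in C^{0,\kappa/(1-\kappa)}(\ol Y)$. The dual statement also holds.
\end{lemma}

\begin{proof}
We first extend the diameter bound to a base point $x\in X$. For $h\geq c\,h(x)$, this follows from $S_h(x)\subset S_{Ch}(z(x))$.

For smaller $h$, normalize $K_{h(x)}$ as in Lemma~\ref{lem:pog}. By Lemma~\ref{lem:sec}(c) and its dual, the rescaled $S_1$ and $S_1^*$ are both comparable to $B_1$. The rescaled $d$ and $d^*$, divided by their maxima on these sets, are concave. So they are uniformly positive and Lipschitz near $0$. The rescaled $a$ and $b$ are uniformly H\"older continuous. By \eqref{eq:mass}, $\det D^2u\sim1$ near $0$. Caffarelli's interior $C^{1,\epsilon}$ and $C^{2,\epsilon}$ estimates (\cite{C0,C1}) then give $D^2u\sim\mathrm{Id}$ in a fixed ball around $0$. Therefore,
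\[
\diam S_h(x)\leq C(h/h(x))^{\frac12}\diam S_{h(x)}(x)\leq Ch^\kappa.
\]

Consequently, $|x-x'|\leq C\delta(x,x')^\kappa\leq C|x-x'|^\kappa|Tx-Tx'|^\kappa$ for all $x,x'\in\ol X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
Part (i) follows from \eqref{eq:A} and the dual of Lemma~\ref{lem:global}. For (ii), Proposition~\ref{prop:B} and the dual of Proposition~\ref{prop:pog} give $\diam S_h\leq h^{\frac1{1+\gamma}-o(1)}$, and we apply Lemma~\ref{lem:global}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Part (i) is Proposition~\ref{prop:obl}. Fix $z\in\partial X$. By (i), there is a linear map $\Theta$, bounded together with its inverse, that takes $\{x_n=0\}$ to the tangent plane of $X$ and $e_n$ to $\nu_Y$. We replace $u$, $X$, and $Y$ by $u\circ\Theta$, $\Theta^{-1}X$, and $\Theta^tY$. We keep the names $d$ and $d^*$ for the old distance functions in the new variables, and absorb constant factors into $a$ and $b$. Then $u_n\geq0$, and
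\begin{equation}\label{eq:flat}
x_n-C|x|^{1+\tau}\leq d\leq x_n\quad\text{and}\quad y_n-C|y|^{1+\sigma}\leq d^*\leq y_n.
\end{equation}

\subsection{Blow-ups}
Let $D_h:=\diag(h^{1/2}\mathrm{Id}',h^{1/(1+\gamma)})$. We call a matrix $A=\diag(A',a_n)$, with $a_n>0$, \emph{balanced} at height $h$ if
\[
a(0)(\det A)^2a_n^{\alpha+\beta}=b(0)h^{n+\beta}.
\]
In this case, $\tilde u(x):=u(Ax)/h$ solves
\begin{equation}\label{eq:resc}
\det D^2\tilde u=\frac{\tilde a\,\tilde d^{\,\alpha}}{\tilde b(\nabla\tilde u)\,\tilde d^*(\nabla\tilde u)^\beta}\quad\text{in }\tilde X:=A^{-1}X,
\end{equation}
where
\[
\tilde a=\frac{a(Ax)}{a(0)},\quad\tilde d=\frac{d(Ax)}{a_n},\quad\tilde b=\frac{b(hA^{-t}y)}{b(0)},\quad\tilde d^*=\frac{a_n}h\,d^*(hA^{-t}y).
\]
Suppose that $A=RD_h$, with $|R|+|R^{-1}|\leq\Lambda$. On bounded sets, $|Ax|\leq C\Lambda h^{1/(1+\gamma)}$ and $|hA^{-t}y|\leq C\Lambda h^{1/2}$. So, by \eqref{eq:flat} and the choice of $\lambda$,
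\begin{equation}\label{eq:defect}
|\tilde a-1|+|\tilde b-1|+|\tilde d-x_n|+|\tilde d^*-y_n|\leq C\Lambda^3h^{\frac\lambda2}\quad\text{on bounded sets.}
\end{equation}
Indeed, the four errors have orders $h^{\mu/(1+\gamma)}$, $h^{\omega/2}$, $h^{\tau/(1+\gamma)}$, and $h^{(\sigma-\sigma_0)/2}$.

\begin{lemma}\label{lem:blow}
For small $h$, there is a balanced $A=RD_h$, with $|R|+|R^{-1}|\leq h^{-o(1)}$, such that $|\tilde u-U|\leq o(1)$ on bounded subsets of $\tilde X$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:B}, \eqref{eq:tang}, and \eqref{eq:rho}, we have $|x'|\leq h^{1/2-o(1)}$ on $S_h$. Let $r:=h^{1/2-c}$, with $c$ small. By \eqref{eq:A} and Proposition~\ref{prop:B}, the graphs defining $\partial X$ and $\partial Y$ over the ball $B_r'$ have heights $o(p_h)$ and $o(q_h)$. Hence $\max_{S_h}x_n\sim p_h$ and $\max_{S_h^*}y_n\sim q_h$.

Since $u_n\geq0$, the vertical segment from a point of $S_h$ down to $\partial X$ lies in $S_h$. So $p_he_n\in CK_h$. Now let $x\in K_h$, with $x_n\geq0$ and $|x'|\leq r$. Then $x+p_he_n\in\ol X\cap CK_h\subset S_{Ch}$. It follows that $|x'|\leq h^{1/2-o(1)}<r$ and $x_n\leq Cp_h$. As $K_h$ is convex and symmetric, these bounds hold on all of $K_h$. Therefore,
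\[
K_h\sim(K_h\cap\{x_n=0\})\times[-p_h,p_h]\sim A(B_1),\quad\text{with }A=\diag(A',p_h).
\]
The singular values of $A'$ are $h^{1/2+o(1)}$, by \eqref{eq:A} and the bound on $|x'|$.

We also find that $p_hq_h\sim h$, $|S_h|\sim\det A$, and $|S_h^*|\sim h^n/\det A$. By \eqref{eq:mass}, $A$ becomes balanced when we multiply its last entry by a factor comparable to $1$. In particular, $p_h=h^{1/(1+\gamma)+o(1)}$.

Take any sequence of base points and heights $h\to0$. By Lemma~\ref{lem:sec}, the functions $\tilde u$ and their dual potentials are locally uniformly Lipschitz. By \eqref{eq:defect}, each subsequential limit $u_\infty$ pushes the density $x_n^\alpha$ on $\{x_n>0\}$ to the density $y_n^\beta$ on $\{y_n>0\}$. The Liouville theorem of \cite[Theorem 1.4]{JS} states that such a convex function is the sum of a uniformly convex quadratic polynomial in $x'$ and a positive multiple of $x_n^{1+\gamma}$. Since $u_\infty\geq0=u_\infty(0)$, we have $u_\infty\circ Q=U$ for some $Q=\diag(Q',q_n)$. The matrices $Q$ and $Q^{-1}$ are bounded, because the sections are normalized. Also, $q_n^{\alpha+\beta}(\det Q)^2=1$, because $u_\infty$ and $U$ solve the same equation. Replacing $A$ by $AQ$ proves the lemma.
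\end{proof}

\subsection{The expansion}
Let $\mathcal C_r:=D_r(B_1'\times(-1,1))$. We use the following improvement of flatness.

\begin{lemma}[{\cite[Lemma 5.2]{JS}}]\label{lem:JS}
Given $\lambda\in(0,1)$, there are $\delta_0,\epsilon_0,\theta\in(0,1)$ and $C_1$ with the following property. Let $\epsilon\leq\epsilon_0$ and $\epsilon':=\delta_0\epsilon$. Let $\Omega\cap\mathcal C_1$ be the region above a graph through the origin, with $0\leq x_n\leq\epsilon'$ on $\partial\Omega\cap\mathcal C_1$. Let $w\in C^1(\ol\Omega\cap\mathcal C_1)$ be convex, with $w(0)=0$, $w_n\geq0$, and $w_n\leq\epsilon'$ on $\partial\Omega\cap\mathcal C_1$. Suppose that, in $\Omega\cap\mathcal C_1$,
\[
\frac{1-\epsilon'}{1+\epsilon'}\frac{(x_n-\epsilon')_+^\alpha}{w_n^\beta}\leq\det D^2w\leq\frac{1+\epsilon'}{1-\epsilon'}\frac{x_n^\alpha}{(w_n-\epsilon')_+^\beta}\quad\text{and}\quad|w-U-\zeta\cdot x'|\leq\epsilon.
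\]
Then there are $Q=\diag(Q',q_n)$ and $\zeta'$ such that $|Q-\mathrm{Id}|+|\zeta'-\zeta|\leq C_1\epsilon$, $q_n^{\alpha+\beta}(\det Q)^2=1$, and
\[
\big|\theta^{-1}w(QD_\theta x)-U-\theta^{-\frac12}(Q')^t\zeta'\cdot x'\big|\leq\theta^{\frac\lambda2}\epsilon\quad\text{in }(QD_\theta)^{-1}\Omega\cap\mathcal C_2.
\]
\end{lemma}

\begin{proof}[Proof of {\rm(ii)}]
Fix a small $\epsilon$, and then a small $h$, both independent of $z$. Let $A=R_0D_h$ be given by Lemma~\ref{lem:blow}. Set $h_k:=\theta^kh$ and $\epsilon_k:=\theta^{k\lambda/2}\epsilon$. We construct balanced matrices $A_k=R_kD_{h_k}$, with $|R_k^{-1}R_{k+1}-\mathrm{Id}|\leq C_1\epsilon_k$, and slopes $\zeta_k$ such that $u_k(x):=u(A_kx)/h_k$ satisfies
\begin{equation}\label{eq:iter}
|u_k-U-\zeta_k\cdot x'|\leq\epsilon_k\quad\text{in }A_k^{-1}X\cap\mathcal C_2.
\end{equation}
For $k=0$, we take $\zeta_0=0$.

Suppose that \eqref{eq:iter} holds up to $k$. Then $|R_k|+|R_k^{-1}|\leq h^{-o(1)}$. So, on any fixed bounded set, the errors in \eqref{eq:defect} are at most $\delta_0\epsilon_k$ if $h$ is small. Since $u_k\geq0$, the slope $\zeta_k$ is bounded. Then convexity and $\partial_nu_k\geq0$ bound $\nabla u_k$ in $\mathcal C_1$. As $T(\partial X)=\partial Y$, equation \eqref{eq:resc} shows that Lemma~\ref{lem:JS} applies to $u_k$. It gives \eqref{eq:iter} for $k+1$, with $R_{k+1}=R_kQ$.

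If $|\zeta_k|\geq C\epsilon_k$ for some $k$ and a large $C$, then the recursion $\zeta_{k+1}=\theta^{-1/2}(Q')^t\zeta_k'$ makes $|\zeta_k|$ grow geometrically. This is impossible, so $|\zeta_k|\leq C\epsilon_k$ for all $k$. The matrices $R_k$ converge to some $M$, with $|R_k-M|\leq C\epsilon_k$. Since $U\circ D_t=tU$, the expansion of $u$ follows. In the original variables, the linear map is $\Theta M$.

For small $t$, let $u_t(x):=u(MD_tx)/t$. The matrix $MD_t$ is balanced. On bounded sets, $|u_t-U|\leq Ct^{\lambda/2}$, and the domain of $u_t$ lies between $\{x_n>Ct^{\lambda/2}\}$ and $\{x_n>0\}$. Hence the Legendre transform of $u_t$ differs from $U^*$ by at most $Ct^{\lambda/2}$ on bounded subsets of $\{y_n\geq0\}$. This is the expansion of $v$.
\end{proof}

\subsection{Global regularity}

\begin{proof}[Proof of {\rm(iii)}]
We return to the original variables. By (ii), $\diam S_h\leq Ch^{1/(1+\gamma)}$ at boundary points. So Lemma~\ref{lem:global} gives $T^{-1}\in C^{0,1/\gamma}(\ol Y)$.

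Let $z\in\partial X$, let $M$ be as in (ii), and let $E\Subset\{x_n>0\}$ be a fixed box. Consider \eqref{eq:resc} with $A=MD_h$. The functions $\tilde d$ and $\tilde d^*$ are concave and, by \eqref{eq:defect}, close to linear functions. So they are within $Ch^{\lambda/2}$ of $x_n$ and $y_n$ in the Lipschitz norm on bounded sets. Also, $\tilde a-1$ and $\tilde b-1$ have $C^{0,\lambda}$ norms at most $Ch^{\lambda/2}$. We apply Caffarelli's interior estimate to $\tilde u$, and then Schauder's estimate to the linear equation satisfied by $\tilde u-U$. For small $h$, this gives
\[
\|\tilde u-U\|_{C^{2,\lambda}(E)}\leq Ch^{\frac\lambda2}.
\]
Since $|D_h^{-1}|\leq h^{-1/2}$, we find, on $E_{z,h}:=z+MD_hE$, that
\begin{equation}\label{eq:D2}
D^2u=P_z+\big(\nu_X(z)\cdot(x-z)\big)^{\gamma-1}N_z+\mathcal E,\qquad|\mathcal E|\leq Ch^{\frac\lambda2},\qquad[\mathcal E]_{C^{0,\lambda}}\leq C.
\end{equation}
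Here $P_z$ and $N_z$ are bounded constant matrices, and we take $N_z=0$ if $\gamma=1$. By \eqref{eq:defect}, the bound on $|\mathcal E|$ persists if $\nu_X(z)\cdot(x-z)$ is replaced by $d(x)$.

Let $x\in X$ be close to $\partial X$, and let $z=z(x)$ and $h=h(x)$. By \eqref{eq:quasi} and (ii), the bodies $K_h$ based at $x$ and at $z$ are both comparable to $MD_hB_1$. By Lemma~\ref{lem:sec}(c), $B_{ch^{1/2}}(x)\subset E_{z,h}$ for a suitable fixed $E$. It follows that $d(x)\sim h^{1/(1+\gamma)}$, $d^*(Tx)\sim h^{\gamma/(1+\gamma)}$, and $|D^2u(x)|\leq C$. This proves the comparison of distances and shows that $T$ is Lipschitz.

Finally, let $x_1$ and $x_2$ be close to $\partial X$, with $r:=|x_1-x_2|$ small, and let $z_i:=z(x_i)$. If $r\leq c\,h(x_i)^{1/2}$ for some $i$, then \eqref{eq:D2} gives the required H\"older bound.

Otherwise, put $h:=r^2$. Then $h(x_i)\leq Ch$ and $\delta(x_1,x_2)\leq Ch$, so $\delta(z_1,z_2)\leq Ch$. Enlarging $E$, we can choose two points of $E_{z_1,h}\cap E_{z_2,h}$ whose distances to $\partial X$ are comparable to $h^{1/(1+\gamma)}$ and have ratio close to $2$. Comparing the two expressions \eqref{eq:D2} at these points yields
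\[
|P_{z_1}-P_{z_2}|+h^{\sigma_0}|N_{z_1}-N_{z_2}|\leq Cr^\lambda.
\]
Since $d(x_i)^{\gamma-1}\leq Ch^{\sigma_0}$, we conclude that
\[
|D^2u(x_1)-D^2u(x_2)|\leq Cr^\lambda+C|d(x_1)^{\gamma-1}-d(x_2)^{\gamma-1}|.
\]
Together with the interior estimates, this proves (iii).
\end{proof}

\subsection{Necessity of the threshold}

\begin{proof}[Proof of the converse]
Decreasing $\lambda$, we may assume that $\lambda\leq\tau$ and that
\[
1+\sigma:=(1+\sigma_0)(1+\lambda/2)\leq2.
\]
Fix $z\in\partial X$, and let $u_h(x):=u(MD_hx)/h$ and $\epsilon:=h^{\lambda/2}$. On bounded sets, $|u_h-U|\leq C\epsilon$, and the boundary of the domain of $u_h$ lies in $\{0\leq x_n\leq C\epsilon\}$.

Let $|y'|\leq1$ and $0<y_n\leq1$. The minimum of $U-x\cdot y$ over the half-space is $-\frac12|y'|^2-c_{\alpha,\beta}\,y_n^{1+1/\gamma}$. On $\{0\leq x_n\leq C\epsilon\}$, this function is at least $-\frac12|y'|^2-C\epsilon$. So, if $y_n^{1+1/\gamma}\geq C\epsilon$ with $C$ large, then $u_h-x\cdot y$ has an interior minimum, and $y$ lies in the rescaled target.

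Undoing the scaling for all small $h$, we see that $M^tY$ contains $\{y_n>C|y'|^{1+\sigma}\}$ near the origin. This holds uniformly at every point of $\partial Y$. As $Y$ is convex, it is $C^{1,\sigma}$, and $\sigma>\sigma_0$.
\end{proof}

\end{document}
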